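\documentclass[12pt,notitlepage]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bH}{\mathbf H}
\newcommand{\bb}{\mathbf b}
\newcommand{\ochi}{\overline{\chi}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Character sums beyond the Weyl bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a primitive Dirichlet character of squarefree conductor $q$. We show that smooth sums of $\chi$ of length $N=q^{1/2+\theta}$ are $O(N^{1/2}q^{1/6-c\theta^2+\varepsilon})$, where $c>0$ is absolute. This saves a power over the Weyl bound at every length other than $q^{1/2+o(1)}$, for every character, even when $q$ is prime.

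We obtain a corresponding improvement for $L(s,\chi)$ off the critical line. At the central point, a sub-Weyl bound follows from any positive proportion of the low zeros predicted by the Riemann hypothesis.
\end{abstract}
\maketitle

\section{Introduction}
Let $\chi$ be a primitive character to a squarefree modulus $q>1$, let $W$ be a smooth function with compact support in $(0,\infty)$, and consider
\[
 S(N)=\sum_n\chi(n)W(n/N).
\]
When $q$ is prime and $N$ is near $q^{1/2}$, there are two main methods for estimating $S(N)$. The older one is that of Burgess \cite{Bu}. The other locates $|L(1/2+it,\chi)|^6$ in the continuous spectrum of a cubic moment of nonnegative central values. It was introduced by Conrey and Iwaniec \cite{CI} for quadratic $\chi$, made uniform in $t$ by Young \cite{Y1}, and extended to general $\chi$ by Petrow and Young \cite{PY}, using the description of the Eisenstein series in \cite{Y2}. The outcome \cite[Corollary 1.3]{PY} is the Weyl bound
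\begin{equation}\label{eq:Weyl}
 L(\tfrac12+it,\chi)\ll (q(1+|t|))^{1/6+\varepsilon},
\end{equation}
which gives $S(N)\ll N^{1/2}q^{1/6+\varepsilon}$. The exponent $1/6$ has been lowered for high prime powers \cite{Mi} and for smooth moduli \cite{Ir}, by arguments that depend on factoring $q$.

Our main purpose is to pass the exponent $1/6$ with no assumption on the prime factors of $q$ and with no exceptional characters. We prove that there are absolute constants $c,C>0$ such that, for $|\theta|,|\kappa|\le1/2$,
\begin{align}
 S(N)&\ll N^{1/2}q^{1/6-c\theta^2+\varepsilon}\qquad (N=q^{1/2+\theta}),\label{eq:introS}\\
 L(\tfrac12+\kappa,\chi)&\ll q^{1/6-\kappa/2+C\kappa^2+\varepsilon}.\label{eq:introL}
\end{align}
The precise statements are Theorems \ref{thm:L} and \ref{thm:S}.

These bounds should be compared with the consequences of the zero-free half-plane $\re s>7/8$ announced in \cite{OAI}, and slightly widened in \cite{Liu,XS}. (We make no use of those results.) That half-plane gives $S(N)\ll N^{7/8}q^{\varepsilon}$. This beats the Weyl bound for $N<q^{4/9}$ and, by Poisson summation, for $N>q^{5/9}$. Well inside the intervening range, \eqref{eq:introS} appears to be the first improvement on the Weyl bound for prime moduli. More generally, interpolating \eqref{eq:Weyl} with a zero-free half-plane $\re s>\Theta$ gives the exponent $1/6-\kappa/(6\Theta-3)$ in \eqref{eq:introL}. To first order in $\kappa$, our bound is therefore as strong as $\Theta=5/6$. By convexity, it improves the interpolated bound throughout $1/2<\re s<\Theta$, for any admissible $\Theta>5/6$.

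We fall short of an unconditional sub-Weyl bound for $L(1/2,\chi)$ itself. By \eqref{eq:introS}, only the terms with $n=q^{1/2+o(1)}$ stand in the way. In Corollary \ref{coro:zeros} we show that a sub-Weyl bound does hold if small discs about $s=1/2$ contain a positive proportion, however small, of the expected number of zeros.

The difficulty with the cubic moment is that its off-diagonal terms are only known to be no larger than its main term, so there is no room for an amplifier. In Section \ref{sec:prelim} we replace two of the three central values by Dirichlet polynomials of length $q/Y$, and express the resulting moment as a sum over integer matrices. In Section \ref{sec:moment} we find that the off-diagonal terms are bilinear forms of length about $q/Y$ with a hypergeometric kernel modulo $q$. We save a power in these forms as soon as $Y$ is a power of $q$, and can then amplify. In Section \ref{sec:main} we remove the remaining central value by complex analysis. The bilinear estimate is proved in Section \ref{sec:bilinear}.

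\section{Acknowledgments}
The method owes its use of positivity to \cite{CI,PY}, and its amplifier to Duke, Friedlander and Iwaniec \cite{DFI1}. The idea of reaching the cubic moment through Schwartz functions on matrices comes from Bruggeman and Motohashi \cite{BM} and Wu \cite{Wu}. The bilinear estimate combines the shifts and dilations of Burgess's method with the comparison of traces and multiplicities of Sarnak and Xue \cite{SX}. Earlier bounds for bilinear forms with trace functions, aimed at lengths near $q^{1/2}$, are in \cite{KMS,FKMS}, and Pascadi \cite{Pa} used traces of powers in the case of Kloosterman sums. Deducing pointwise bounds for complete sums from their moments is in the spirit of \cite{Xu}.

\section{Definitions}
\subsection{Conventions}
Write $\chi(-1)=(-1)^\nu$ with $\nu\in\{0,1\}$. Let $T\ge2$ be a parameter, which will bound the relevant imaginary parts. The notation $U\preccurlyeq V$ means that for each $\varepsilon>0$ there is an $A$ such that $U\ll_\varepsilon q^\varepsilon T^AV$. We may always suppose that $q$ is large in terms of $\varepsilon$. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_j$ is the $\ell^j$ norm of the singular values. We put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$.

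\subsection{Automorphic forms}\label{sec:forms}
Let $\psi=\ochi^2$, regarded as a character modulo $q$. We work with forms of weight $0$ on $\Gamma_0(q)$ with nebentypus $\psi$; see \cite[Sections 4--6]{DFI2}. Choose an orthonormal basis of cusp forms adapted to the decomposition into oldclasses. Let $\int\cdots dF$ denote the sum over this basis, plus $\frac1{4\pi}\sum_{\mathfrak a}\int_\R\cdots dt$ taken over $F=E_{\mathfrak a}(\cdot,1/2+it)$. If $k$ is a smooth, rapidly decaying point-pair invariant with Selberg transform $h$, then
\begin{equation}\label{eq:pretrace}
 \sum_{\gamma\in\Gamma_0(q)}\overline\psi(\gamma)k(\gamma z,w)=2\int h(t_F)F(z)\overline{F(w)}\,dF.
\end{equation}
When $\psi$ is principal there is also a constant on the right. We omit it throughout, since it is annihilated by the functional \eqref{eq:period} below.

As $q$ is squarefree, \cite[Theorem 6.1]{Y2} shows that each $E_{\mathfrak a}$ lies in the oldclass of a single Eisenstein newform. Hence every $F$ is an eigenfunction of $\chi(n)T_n$ for $(n,q)=1$, with eigenvalue $\lambda_F(n)$, say, and satisfies $F(-\overline z)=\epsilon_FF(z)$ with $\epsilon_F=\pm1$. The eigenvalues are real, and
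\begin{equation}\label{eq:Hecke}
 \lambda_F(m)\lambda_F(n)=\sum_{d|(m,n)}\lambda_F(mn/d^2)\qquad\text{for }(mn,q)=1.
\end{equation}
Put $\lambda_F(n)=0$ for $(n,q)>1$. Then $L(s,F)=\sum\lambda_F(n)n^{-s}$ is the $L$-function of $f\otimes\chi$, where $f$ is the newform underlying $F$. We need the following facts, for which see \cite[Sections 2.1--2.3]{PY}. The function $L(s,F)$ is entire and self-dual, with conductor $q^2$ and root number $\epsilon_F$. Thus $L(1/2,F)=0$ if $\epsilon_F=-1$, while if $\epsilon_F=1$ then
\begin{equation}\label{eq:FE}
 q^s\gamma(s,t_F)L(s,F),\qquad \gamma(s,t)=\Gamma_\R(s+\nu+it)\Gamma_\R(s+\nu-it),
\end{equation}
is invariant under $s\mapsto1-s$. Moreover $L(1/2,F)\ge0$. For cusp forms this is a theorem of Guo \cite{Guo}, and for Eisenstein series the value is the square of an absolute value.

\subsection{A period of an Eisenstein series}
For $Y>0$ define
\begin{equation}\label{eq:period}
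 P_Y(F)=\frac{\partial^\nu}{\partial x^\nu}\sum_{j\bmod q}\ochi(j)F\Big(\frac{Y(x+i)+j}{q}\Big)\Big|_{x=0}.
\end{equation}
The Eisenstein series at the cusp $0$ is $E_0(z,s)=\frac12q^{-s}\sum_{(a,b)=1}\psi(a)y^s|az+b|^{-2s}$. For $n\ne0$, its $n$-th Fourier coefficient is
\[
 \frac{2\pi^s\sqrt y\,K_{s-1/2}(2\pi|n|y)}{q^s\Gamma(s)L(2s,\psi)}\sum_{ab=|n|}\psi(a)(b/a)^{s-1/2}.
\]
This is the calculation of \cite[Proposition 4.1]{Y2}, which for $n\neq0$ does not require $\psi$ to be primitive. Put $\lambda(n,w)=\sum_{ab=n}\chi(a)\ochi(b)(b/a)^w$, and define the entire function
\[
 D_Y(w)=\frac1{\Gamma(\frac12+w)}\sum_{n\ge1}\frac{\lambda(n,w)}{\sqrt n}\Big(\frac{nY}q\Big)^{1/2+\nu}K_w\Big(\frac{2\pi nY}{q}\Big).
\]
For $F=E_0(\cdot,1/2-it)$ we then have
\begin{equation}\label{eq:Eis}
 \lambda_F(n)=\lambda(n,it),\qquad L(\tfrac12,F)=|L(\tfrac12+it,\chi)|^2,\qquad |P_Y(F)|\asymp\frac{|D_Y(it)|}{|L(1-2it,\psi)|}.
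\end{equation}

\subsection{Two character sums}
For $u,v$ modulo $q$ and $\gamma=(\begin{smallmatrix}a&b\\c&d\end{smallmatrix})\in M_2(\Z)$, let
\begin{align*}
 H(u,v)&=\ochi(u-v)\sum_{x\bmod q}\ochi(x)\chi(x+u)\chi(x+v),\\
 \cC(\gamma)&=\ochi(\det\gamma)\sum_{x\bmod q}\ochi(x)\chi(a+xc)\chi(b+xd).
\end{align*}
Both factor over the primes dividing $q$. For $q_0|q$ we write $H_{q_0}$ for the sum formed with the component of $\chi$ modulo $q_0$. The definition of $H$ also makes sense for a nontrivial character of any finite field. Directly from the definition,
\begin{equation}\label{eq:Hsym}
 H(ru,rv)=H(u,v)\ \text{ for units }r,\qquad H(v,u)=\chi(-1)H(u,v).
\end{equation}
Over a field we also have $H(0,0)=0$, and $H(u,0)=-1$ for $u\ne0$.

\section{Preliminary formulas}\label{sec:prelim}
\subsection{Fourier transforms}
\begin{lemma}\label{lem:FT}
Let $\F$ be a field with $Q$ elements and let $e$ be a nontrivial additive character of $\F$. Then for all $m,n\in\F$,
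\[
 \sum_{u,v\in\F}H(u,v)e(mu-nv)=Q\,\overline{H(n,m)}.
\]
\end{lemma}
\begin{proof}
Substitute $u=y-x$ and $v=ry-x$. The sums over $x$ and $y$ are Gauss sums, and the left side becomes
\[
 Q\chi(m-n)\sum_r\chi(r)\ochi(1-r)\ochi(m-nr).
\]
If $n\ne0$, put $r=-x/n$. If $n=0$, use $\sum_r\chi(r)\ochi(1-r)=-\chi(-1)$.
\end{proof}

\begin{lemma}\label{lem:CT}
Let $\widetilde\cC(a^*,b^*,c,d)=\sum_{a,b\bmod q}\cC(\gamma)e((aa^*-bb^*)/q)$. Then
\[
 \widetilde\cC(a^*,b^*,c,d)=q\sum\pm q_1q_2\,\overline{H_{q_0}(b^*d,a^*c)},
\]
where the sign depends only on $q_2$, and the sum is over $q_0q_1q_2=q$ subject to
\begin{equation}\label{eq:conditions}
 q_1|(a^*,c),\quad (a^*c,q_2)=1,\qquad q_2|(b^*,d),\quad (b^*d,q_1)=1.
\end{equation}
\end{lemma}
\begin{proof}
The right side is unchanged when $a^*$ and $b^*$ are multiplied by the same unit. By the Chinese remainder theorem we may therefore take $q=p$ prime, and work in $\F_p$. If $cd\ne0$ then $\cC(\gamma)=H(a/c,b/d)$, and Lemma \ref{lem:FT} applies. If $c=0\ne d$ then
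\begin{equation}\label{eq:degenerate}
 \cC(\gamma)=\delta_{a\ne0}(p\delta_{b=0}-1),
\end{equation}
so $\widetilde\cC=p\delta_{b^*\ne0}(p\delta_{a^*=0}-1)$, as claimed. The case $d=0\ne c$ follows on exchanging the columns of $\gamma$, which multiplies $\cC$ by $\chi(-1)$. If $c=d=0$ then both sides vanish.
\end{proof}

\subsection{An approximate functional equation}
Let $k_0\ge0$ be a smooth point-pair invariant of total mass $1$, supported on distances at most $1/(10T)$, with each derivative of size $T^{O(1)}$. Let $k=k_0*k_0$. Its transform $h$ is nonnegative on the spectrum, and $h(t)\gg1$ for $t\in[-T,T]$. We regard $k$ as an $O(2)$-bi-invariant function on the matrices of determinant $\pm1$. Fix $\omega\in C_c^\infty(0,\infty)$ of integral $1$, and set
\[
 \Phi(g)=\sgn(\det g)^\nu\,\omega(|\det g|)\,k(|\det g|^{-1/2}g),\qquad g\in M_2(\R).
\]
Both $\Phi$ and its Fourier transform $\widehat\Phi$ are Schwartz functions, with each seminorm of size $T^{O(1)}$. Both transform by $\det^\nu$ under $O(2)$ on either side.

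Let $g_z\in SL_2(\R)$ be upper triangular, with positive diagonal and $g_zi=z$. For $\Psi=\Phi$ or $\pm\widehat\Phi$ and $y>0$, let $h_\Psi(y,t)$ be the Selberg transform of $\Psi(\sqrt y\,g_z^{-1}g_w)$. Then
\[
 Z_\Psi(s,t)=\int_0^\infty h_\Psi(y,t)y^{s-1/2}dy
\]
is a Godement--Jacquet integral. Its local functional equation \cite{GJ} states that
\begin{equation}\label{eq:GJ}
 Z_{\Phi^*}(1-s,t)/\gamma(1-s,t)=Z_\Phi(s,t)/\gamma(s,t),
\end{equation}
where $\Phi^*=\pm\widehat\Phi$, with a sign depending only on $\nu$.

\begin{lemma}\label{lem:AFE}
For every $F$,
\[
 h(t_F)L(\tfrac12,F)=(1+\epsilon_F)\sum_{\Psi\in\{\Phi,\Phi^*\}}\int_0^{\sqrt q}\sum_{n\ge1}\sqrt n\,\lambda_F(n)h_\Psi\Big(\frac n{X^2},t_F\Big)\frac{dX}{X^3}.
\]
\end{lemma}
\begin{proof}
We may assume $\epsilon_F=1$. Since $h_\Phi(y,t)=\omega(y)h(t)$, the function $Z_\Phi(s,t)$ is entire in $s$, decays rapidly in vertical strips, and equals $h(t)$ at $s=1/2$. Integrate $q^sZ_\Phi(\frac12+s,t_F)L(\frac12+s,F)/s$ along $\re s=\pm2$, and apply \eqref{eq:FE} and \eqref{eq:GJ} on the left line. This gives
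\[
 h(t_F)L(\tfrac12,F)=\sum_\Psi\sum_{n\ge1}\frac{\lambda_F(n)}{\sqrt n}\int_{n/q}^\infty h_\Psi(y,t_F)\,dy.
\]
Now put $y=n/X^2$.
\end{proof}

\subsection{A sum over matrices}
For $(\ell,q)=1$ define the twisted moment
\[
 \mathcal M(\ell)=\int h(t_F)L(\tfrac12,F)\lambda_F(\ell)|P_Y(F)|^2\,dF.
\]
For a Schwartz function $\Psi$ on $M_2(\R)$, put
\[
 \cS(\Psi;\ell,X)=\frac{\ell}{X^2}\sum_{\substack{\gamma\in M_2(\Z)\\ \ell|\det\gamma}}\cC(\gamma)\,\Psi\left(\frac1X\begin{pmatrix}a&b/Y\\cY&d\end{pmatrix}\right).
\]
Also let $\Psi^\flat(g)$ be the value at $x=x'=0$ of $\partial_x^\nu\partial_{x'}^\nu\Psi\big((\begin{smallmatrix}1&-x\\&1\end{smallmatrix})g(\begin{smallmatrix}1&x'\\&1\end{smallmatrix})\big)$. This is again a Schwartz function.

\begin{prop}\label{prop:geometric}
We have
\[
 \mathcal M(\ell)=\frac1{2\sqrt\ell}\sum_{\Psi\in\{\Phi,\Phi^*\}}\ \sum_{\ell_1\ell_2=\ell}\int_0^{\sqrt{q\ell_1/\ell_2}}\cS(\Psi^\flat;\ell_1,X)\frac{dX}X.
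\]
\end{prop}
\begin{proof}
Multiply Lemma \ref{lem:AFE} by $\lambda_F(\ell)$, apply \eqref{eq:Hecke}, and rescale $X$. This shows that $h(t_F)L(\frac12,F)\lambda_F(\ell)$ equals
\begin{equation}\label{eq:twistedAFE}
 \frac{1+\epsilon_F}{\sqrt\ell}\sum_\Psi\sum_{\ell_1\ell_2=\ell}\int_0^{\sqrt{q\ell_1/\ell_2}}\frac{\ell_1}{X^2}\sum_{\ell_1|n}\sqrt n\,\lambda_F(n)h_\Psi\Big(\frac n{X^2},t_F\Big)\frac{dX}X.
\end{equation}
Let $n\ge1$ be coprime to $q$. Let $\delta$ run over the integer matrices of determinant $\pm n$ whose lower-left entry is divisible by $q$, and write $a_\delta$ for the upper-left entry. We claim that
\begin{equation}\label{eq:kernel}
 \sum_\delta\ochi(\det\delta)\chi^2(a_\delta)\Psi\Big(\frac{g_z^{-1}\delta g_w}X\Big)=2\int(1+\epsilon_F)\sqrt n\,\lambda_F(n)h_\Psi\Big(\frac n{X^2},t_F\Big)F(z)\overline{F(w)}\,dF.
\end{equation}
Indeed, $\sqrt n\,T_nF(z)$ is the sum of $\psi(a_\delta)F(\delta z)$ over the cosets $\Gamma_0(q)\delta$ of determinant $n$. Apply $\sqrt n\,\chi(n)T_n$ to \eqref{eq:pretrace} in the variable $z$, and replace each matrix by its adjugate. This produces the terms of determinant $n$. Replacing $w$ by $-\overline w$ then produces the terms of determinant $-n$, because $\chi(-1)=(-1)^\nu$.

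Apply $P_Y$ to \eqref{eq:kernel} in $z$, and its conjugate in $w$. With $\sigma_j=(\begin{smallmatrix}1&j\\&q\end{smallmatrix})$, the matrices that occur are $\gamma=\sigma_j^{-1}\delta\sigma_{j'}$, and these are integral. Conversely, for integral $\gamma$, the matrix
\[
 \delta=\sigma_j\gamma\sigma_{j'}^{-1}=\begin{pmatrix}a+jc&(b+jd-j'(a+jc))/q\\qc&d-j'c\end{pmatrix}
\]
is integral precisely when $j'(a+jc)\equiv b+jd\pmod q$. Summing $\ochi(j)\chi(j')\ochi(\det\gamma)\chi^2(a+jc)$ over such $j,j'$ gives $\cC(\gamma)$. Inserting this into \eqref{eq:twistedAFE} completes the proof. The interchanges are justified by the rapid decay of $h_\Psi(y,t)$ in $y$ and $t$, for $y$ bounded away from $0$.
\end{proof}

\section{An amplified cubic moment}\label{sec:moment}
Let $\mathcal N(q,M)$ be the operator norm of the matrix $H_q(m,n)$ indexed by the integers $0<|m|,|n|\le M$. All of our savings come from the following estimate.

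\begin{prop}\label{prop:bilinear}
For squarefree $q\ge1$, any $M\ge1$, and any integer $k\ge2$,
\[
 \mathcal N(q,M)\ll_{k,\varepsilon}q^\varepsilon\Big(M+q\min\big(1,Mq^{-1+\frac1{k-1}}\big)^{\frac1{2k}}\Big).
\]
\end{prop}
The proof is independent of the rest of the paper, and we postpone it to Section \ref{sec:bilinear}. In the present section we suppose that
\[
 Y=q^\eta,\qquad 0\le\eta\le2/5.
\]
All estimates are uniform in $\eta$.

\begin{lemma}\label{lem:S}
Let $(\ell,q)=1$, $\ell\le q$, and $q^{-1}\le X\le\sqrt{q\ell}$. Then
\[
 \cS(\Psi;\ell,X)\ll q^{1+\varepsilon}\big(1+\ell^5q^{-\eta^2/16}\big).
\]
The implied constant is a Schwartz seminorm of $\Psi$, which depends only on $\varepsilon$.
\end{lemma}
\begin{proof}
By expanding in Hermite functions, we may assume that $\Psi$ is a product of functions of the four entries. We truncate sums at $q^\varepsilon$ times their natural lengths, with negligible error, and suppress factors $q^{O(\varepsilon)}$.

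Suppose $c=0$. Then $ad\ne0$, and $|\cC(\gamma)|\le(b,q)$ by \eqref{eq:degenerate}. There are $O(X^2/\ell)$ pairs $a,d$ with $\ell|ad$, so these terms contribute $O(q+XY)$. In the same way, the terms with $d=0$ contribute $O(q+X)$. Both bounds are acceptable, since $XY\le\ell^{1/2}q^{9/10}$.

For $cd\ne0$, split the sum into at most $\ell^4$ classes of $\gamma$ modulo $\ell$, and apply Poisson summation modulo $\ell q$ in $a$ and $b$. Each class contributes
\[
 \frac{Y}{\ell q^2}\sum_{a^*,b^*}\sum_{cd\ne0}w_1(a^*)w_2(b^*)w_3(c)w_4(d)\,\widetilde\cC(a^*,b^*,c,d),
\]
where the $w_i$ are bounded, and
\[
 a^*\ll\frac{\ell q}X,\qquad b^*\ll\frac{\ell q}{XY},\qquad c\ll\frac XY,\qquad d\ll X.
\]
The point is that both $a^*c$ and $b^*d$ are $O(M)$, where $M=\ell q/Y$.

We now insert Lemma \ref{lem:CT}. The terms with $a^*=b^*=0$ vanish. If $a^*=0\ne b^*$ then $\widetilde\cC\ll q(c,q)$, and if $b^*=0\ne a^*$ then $\widetilde\cC\ll q(d,q)$. Over all classes these terms contribute $O(\ell^3Yq^{-1}XM)=O(\ell^4X)$, which is acceptable.

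For the remaining terms, fix $q_0,q_1,q_2$. The conditions \eqref{eq:conditions} do not link $m=b^*d$ with $n=a^*c$, so we obtain a bilinear form $\sum\alpha_m\beta_n\overline{H_{q_0}(m,n)}$. Its coefficients are bounded by the divisor function, and are supported on nonzero multiples of $q_2^2$ and $q_1^2$, respectively. Hence $\|\alpha\|\|\beta\|\ll M/(q_1q_2)$, and the total contribution is
\[
 \ll\ell^4\max_{q_0|q}\mathcal N(q_0,O(M)).
\]
The bound in Proposition \ref{prop:bilinear} increases with the modulus. If $\eta\le\varepsilon$, it gives $O(\ell q)$. Otherwise take $k=\lceil2/\eta\rceil+1\le4/\eta$. Then $1/(k-1)\le\eta/2$, and the bound is $O(\ell q^{1-\eta^2/16})$.
\end{proof}

\begin{prop}\label{prop:amplified}
We have
\[
 \int_{-T}^Tt^2\,|L(\tfrac12+it,\chi)D_Y(it)|^2\,dt\preccurlyeq q^{1-\eta^2/320}.
\]
\end{prop}
\begin{proof}
The range $X<1/q$ in Proposition \ref{prop:geometric} is negligible, because $\cC(\gamma)=0$ unless $|\det\gamma|\ge1$. So for $\ell\le q$, Lemma \ref{lem:S} gives
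\begin{equation}\label{eq:twisted}
 \mathcal M(\ell)\preccurlyeq q\,\ell^{-1/2}\big(1+\ell^5q^{-\eta^2/16}\big).
\end{equation}
Let $R=q^{\eta^2/320}$, and write $F_t=E_0(\cdot,1/2-it)$. We have \eqref{eq:Eis}, and $tL(1-2it,\psi)\preccurlyeq1$ for $|t|\le T$. It is therefore enough to show, for each $t_0$, that
\begin{equation}\label{eq:short}
 \int_{|t-t_0|\le1/(8\log q)}h(t)L(\tfrac12,F_t)|P_Y(F_t)|^2\,dt\preccurlyeq q/R.
\end{equation}
If $R\le q^\varepsilon$, this follows from positivity and \eqref{eq:twisted} with $\ell=1$. Otherwise let $\mathcal P$ be the set of primes $r\le R$ not dividing $q$, so that $|\mathcal P|\gg R/\log q$, and put
\[
 \mathcal A(F)=\sum_{r\in\mathcal P}\big(\lambda(r,it_0)\lambda_F(r)-\lambda_F(r^2)\big).
\]
We have $\lambda(r,it)=2\re(\chi(r)r^{-it})$ and $\lambda_F(r^2)=\lambda_F(r)^2-1$. Hence $\mathcal A(F_t)\ge|\mathcal P|/2$ in the range of \eqref{eq:short}. By \eqref{eq:Hecke},
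\[
 \mathcal A(F)^2=\sum_{\ell\le R^4}y_\ell\lambda_F(\ell),\qquad\text{with}\quad\sum_\ell|y_\ell|\ell^{-1/2}\ll R.
\]
Since $h(t_F)L(1/2,F)\ge0$ for all $F$, the left side of \eqref{eq:short} is
\[
 \ll|\mathcal P|^{-2}\sum_\ell y_\ell\mathcal M(\ell)\preccurlyeq\frac qR\big(1+R^{20}q^{-\eta^2/16}\big)=\frac{2q}R.\qedhere
\]
\end{proof}

\section{Bounds for $L$-functions and consequences}\label{sec:main}
\subsection{Off the critical line}
Our first main result is the following. We have made no attempt to optimize the constant.

\begin{theorem}\label{thm:L}
Let $C=10^7$. For each $\varepsilon>0$ there is an $A$ such that
\[
 L(\tfrac12+\kappa+it,\chi)\ll_\varepsilon q^{1/6-\kappa/2+C\kappa^2+\varepsilon}(1+|t|)^A
\]
for all primitive $\chi$ of squarefree conductor $q>1$, all $|\kappa|\le1/2$, and all real $t$.
\end{theorem}

Proposition \ref{prop:amplified} only bounds a product, whose factors could be large at different points. To rule this out we use a form of the classical Remez inequality.

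\begin{lemma}\label{lem:Remez}
Let $f$ be holomorphic with $|f|\le1$ on $|z|\le45$. Suppose that $|f|\le\xi\le1$ on a subset of $[-1,1]$ of measure at least $1/2$. Then $f(z)\ll\xi^{1/2}$ for $|z|\le1$.
\end{lemma}
\begin{proof}
We may take the subset to be closed. For any $n\ge1$, a greedy choice gives points $x_1<\dots<x_n$ in it with gaps at least $1/(2n)$. On $|z|\le1$, the Lagrange polynomial interpolating $f$ at these points is at most
\[
 \xi\sum_{i=1}^n\frac{(4n)^{n-1}}{(i-1)!\,(n-i)!}\le22^n\xi.
\]
By Hermite's integral formula on the circle of radius $45$, the interpolation error is at most $2(2/44)^n$. Choose $n$ with $22^n\asymp\xi^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
Put $\cL_\chi(w)=q^{w/2}L(\frac12+w,\chi)$. For $0\le\kappa\le1/2$, let $\mu(\kappa)$ be the infimum of those $m\ge0$ for which there is an $A$ with
\[
 \cL_\chi(w)\ll q^{1/6+m}(1+|w|)^A\qquad(|\re w|\le\kappa),
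\]
uniformly in $q$ and $\chi$. By the functional equation and the Phragm\'en--Lindel\"of principle, it suffices to check such a bound on the line $\re w=\kappa$. Interpolating \eqref{eq:Weyl} with the trivial bound at $\re w=1/2$ gives $\mu(\kappa)\le\kappa/6$. We shall show that $\mu(\kappa)\le C\kappa^2$. The theorem then follows on rounding $|\kappa|$ up to a finite grid.

Define
\[
 G(u,w)=\frac{\Gamma_\R(\frac12+\nu+u+w)\Gamma_\R(\frac12+\nu+u-w)}{4\Gamma(\frac12+w)}.
\]
For $|\re w|\le1/4$ and $\sigma\ge0$, the Mellin transform of the Bessel function gives
\begin{equation}\label{eq:Mellin}
 D_Y(w)=\frac1{2\pi i}\int_{(\sigma)}G(u,w)\cL_\chi(u+w)\cL_{\ochi}(u-w)Y^{-u}du.
\end{equation}
By Stirling's formula, $G$ is polynomially bounded, and decays exponentially once $|\im u|$ exceeds $|\im w|$. Taking $\sigma=0$ and $\sigma=11/20$, we find for all $Y>0$ and $|\im w|,|t|\le T$ that
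\begin{equation}\label{eq:Dtrivial}
 D_Y(w)\preccurlyeq q^{1/3+2\mu(|\re w|)},\qquad D_Y(it)\preccurlyeq(q/Y)^{11/20}.
\end{equation}

Fix $0<\kappa\le1/180$, on which implied constants may now depend. Put $m=\mu(45\kappa)$ and $\eta_0=102\sqrt m$. Let $t_0\in\R$ and $T=|t_0|+2$. Since $|G(\kappa,it_0)|\gg T^{-1}$, inverting \eqref{eq:Mellin} gives
\begin{equation}\label{eq:inverted}
 |\cL_\chi(\kappa+it_0)|^2\preccurlyeq\int_0^\infty|D_Y(it_0)|Y^\kappa\frac{dY}Y.
\end{equation}
By \eqref{eq:Dtrivial}, the range $Y\le q^{\eta_0}$ contributes $\preccurlyeq q^{1/3+\kappa\eta_0}$, and the range $Y\ge q^{2/5}$ contributes $\preccurlyeq q^{33/100+2\kappa/5}\le q^{1/3}$.

Now let $Y=q^\eta$ with $\eta_0\le\eta\le2/5$. We may choose $V\asymp_\varepsilon q^{1/6+m+\varepsilon}T^A$, independent of $\eta$, with the following two properties. First, by \eqref{eq:Dtrivial},
\[
 |\cL_\chi(w)|\le V\quad\text{and}\quad|D_Y(w)|\le V^2\qquad\text{for }|w-it_0|\le45\kappa.
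\]
Secondly, by Proposition \ref{prop:amplified} and Chebyshev's inequality (after discarding $|t|<\kappa/4$),
\[
 |\cL_\chi(it)D_Y(it)|\le V^3q^{-\eta^2/640}
\]
on a subset of $[t_0-\kappa,t_0+\kappa]$ of measure at least $\kappa$. So one of the two functions $\cL_\chi/V$ and $D_Y/V^2$ is at most $q^{-\eta^2/1280}$ in absolute value on a set of measure at least $\kappa/2$. Apply Lemma \ref{lem:Remez} to that function, with $w=it_0+i\kappa z$. Since $2m\le\eta^2/5120$, we conclude that
\[
 \cL_\chi(\kappa+it_0)\ll q^{1/6+\varepsilon}T^A\qquad\text{or}\qquad D_Y(it_0)\ll q^{1/3-\eta^2/5120+2\varepsilon}T^{2A}.
\]
If the first alternative holds for some $\eta$, it is already the bound we want. Otherwise the second holds for all $\eta$ in the range. We insert it in \eqref{eq:inverted} and use $\kappa\eta-\eta^2/5120\le1280\kappa^2$. In either case we arrive at
\[
 \mu(\kappa)\le\max\big(51\kappa\sqrt{\mu(45\kappa)},\ 640\kappa^2\big).
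\]

Put $g(\kappa)=\mu(\kappa)/\kappa^2$. Then $g(\kappa)\le30$ for $1/180\le\kappa\le1/2$, and
\[
 g(\kappa)\le\max\big(2295\sqrt{g(45\kappa)},\ 640\big)\qquad\text{for }0<\kappa\le1/180.
\]
By induction, $g(\kappa)\le2295^2<C$ for all $\kappa$.
\end{proof}

\subsection{Character sums}
\begin{theorem}\label{thm:S}
Let $c=1/(4C)$ and $W\in C_c^\infty(0,\infty)$. If $\chi$ is primitive of squarefree conductor $q>1$, and $N=q^{1/2+\theta}$ with $|\theta|\le1/2$, then
\[
 \sum_n\chi(n)W(n/N)\ll_{W,\varepsilon}N^{1/2}q^{1/6-c\theta^2+\varepsilon}.
\]
\end{theorem}
\begin{proof}
Mellin inversion on the line $\re s=1/2+\kappa$, together with Theorem \ref{thm:L}, bounds the sum by $N^{1/2}q^{1/6+\kappa\theta+C\kappa^2+\varepsilon}$. Take $\kappa=-\theta/(2C)$.
\end{proof}

\subsection{The central point}
\begin{coro}\label{coro:zeros}
Let $0<r\le1/6$, and let $n_\chi(r)$ be the number of zeros of $L(s,\chi)$ in the disc $|s-1/2|\le r$. Then
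\[
 L(\tfrac12,\chi)\ll_\varepsilon e^{-n_\chi(r)}q^{1/6+8Cr^2+\varepsilon}.
\]
\end{coro}
\begin{proof}
Apply Jensen's formula to $\cL_\chi(w)$ on $|w|\le er$, and use Theorem \ref{thm:L} on the boundary.
\end{proof}

Remark. The Riemann hypothesis gives $n_\chi(r)\sim\pi^{-1}r\log q$ for fixed $r$. This is linear in $r$, while the loss in the corollary is quadratic. Thus, for any $\alpha>0$, a sub-Weyl bound follows if $n_\chi(r)\ge\alpha r\log q$ for a single fixed $r<\alpha/(8C)$.

\section{Proof of the bilinear estimate}\label{sec:bilinear}
\subsection{A hypergeometric sheaf}
Let $\F$ be a field with $Q$ elements, and let $\chi$ be a nontrivial character of $\F^\times$. Let $\bH$ be the operator on $\ell^2(\F)$ with matrix $Q^{-1}H(u,v)$. By \eqref{eq:Hsym}, its adjoint is $\chi(-1)$ times the operator attached to $\ochi$. Let $U_sf(u)=f(u+s)$, and put
\[
 \bH_s=U_s\bH U_{-s},\qquad\mathcal E=\frac1Q\sum_{s\in\F}\bH_s\otimes\overline{\bH_s}.
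\]

\begin{lemma}\label{lem:sheaf}
We have $\|\bH\|\ll1$ and $\|\mathcal E\|_4\ll1$, with absolute implied constants.
\end{lemma}
\begin{proof}
For $t\ne0,1$,
\[
 H(t,1)=\ochi(t-1)\sum_{xy=t}\chi(1-x)\chi(1-y).
\]
Up to normalization, the last sum is the trace function of Katz's hypergeometric sheaf with characters $(1,1;\chi,\chi)$. So by \cite[Theorem 8.4.2]{K2}, $Q^{-1/2}H(t,1)$ is the trace function of a lisse sheaf $\mathcal H$ on $\mathbb P^1-\{0,1,\infty\}$ which has rank $2$ and is tame, pure of weight $0$, and geometrically irreducible. Its local monodromy is a nontrivial unipotent at $0$, and is non-scalar at $1$ and $\infty$. Being irreducible and containing a nontrivial unipotent, its geometric monodromy group contains $SL_2$.

On $\F^\times$ the matrix $\bH$ is a multiplicative convolution. Its eigenvalues are the sums $Q^{-1}\sum_tH(t,1)\rho(t)$, for characters $\rho$, and these are $O(1)$ by Deligne's theorem \cite{De}. The row and column indexed by $0$ have norm at most $Q^{-1/2}$. This proves the first bound.

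For the second, pass to the basis of additive characters, in which $U_s$ is diagonal. By Lemma \ref{lem:FT}, $\mathcal E$ becomes the direct sum over $t\in\F$ of the matrices
\[
 E_t(m,n)=Q^{-2}\,\overline{H(m,n)}H(m+t,n+t).
\]
Their entries are $O(1/Q)$, so $\|E_0\|_4\le\|E_0\|_2\ll1$. For $t\ne0$, the $(n,n')$ entry of $E_t^*E_t$ is
\[
 Q^{-4}\sum_mH(m,n)\overline{H(m+t,n+t)}\ \overline{H(m,n')}H(m+t,n'+t).
\]
Suppose that $0,-t,n,n'$ are distinct. The four factors come from pullbacks of $\mathcal H$ or its dual. These have non-scalar local monodromy exactly at
\[
 \{0,n,\infty\},\quad\{-t,n,\infty\},\quad\{0,n',\infty\},\quad\{-t,n',\infty\},
\]
respectively. Hence none of them is a rank one twist of another, or of the dual of another. By the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{K2}, their joint monodromy group contains $SL_2^4$. Their tensor product thus has no coinvariants, and Deligne's theorem shows that the entry is $O(Q^{-3/2})$. The other $O(Q)$ entries are $O(1/Q)$. Therefore $\|E_t\|_4^4=\|E_t^*E_t\|_2^2\ll1/Q$, and it remains to sum over $t$.
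\end{proof}

\subsection{Traces of long words}
Let $n=2k\ge4$, and read indices modulo $n$. For $\bb=(b_1,\dots,b_n)$ put
\[
 \cW(\bb)=\tr\big(U_{b_1}\bH\,U_{b_2}\bH^*\cdots U_{b_{n-1}}\bH\,U_{b_n}\bH^*\big).
\]
For $i\ne j$ let $b_{i,j}=b_{i+1}+\dots+b_j$ be the sum along the cyclic arc with endpoints $i$ and $j$. Call the index $i$ \emph{free} if $b_{i,j}\ne0$ and $b_{j,i}\ne0$ for all $j\ne i$.

\begin{lemma}\label{lem:words}
Let $\F=\F_p$. Then $\cW(\bb)\ll_np$ for all $\bb$, and $\cW(\bb)\ll_n1$ if at least four indices are free.
\end{lemma}
\begin{proof}
The first bound follows from $\|\bH\|\ll1$. For the second, consider the linear forms $b_{i,j}$ and $b_1+\dots+b_n$. Let $\Lambda\subset\mathbb A^n_{\F_p}$ be the subspace cut out by those forms that vanish at $\bb$, and let $Z\subset\Lambda$ be the open set where none of the others vanishes. Then $Z$ contains $\bb$, and is smooth and geometrically connected, of dimension $d$, say. Over an extension $\F$ of $\F_p$ with $Q$ elements, define $\cW$ using the composition of $\chi$ with the norm.

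We first bound a mean square. If $i$ is free, then $\Lambda$ is stable under $(b_i,b_{i+1})\mapsto(b_i+s,b_{i+1}-s)$. This substitution conjugates the $i$-th factor $\bH$ or $\bH^*$ by $U_s$. Write $|\cW|^2$ as the trace of the word tensored with its complex conjugate, and average over these substitutions at four free indices. Four factors become operators of the type $\mathcal E$, and the other factors have bounded norm. H\"older's inequality and Lemma \ref{lem:sheaf} give
\begin{equation}\label{eq:meansquare}
 \sum_{\bb'\in Z(\F)}|\cW(\bb')|^2\le\sum_{\bb'\in\Lambda(\F)}|\cW(\bb')|^2\ll_nQ^d.
\end{equation}

Next we show that $\cW$ comes from lisse sheaves on the whole of $Z$. Opening the sums gives
\[
 \cW(\bb)=\pm Q^{-n}\sum_{u_1,\dots,u_n}\ \sum_{y_1,\dots,y_n}\ \prod_i\chi^{\pm1}\Big(\frac{(u_i+b_i-y_i)(u_{i+1}-y_i)}{y_i(u_i+b_i-u_{i+1})}\Big).
\]
This is a sum over the complement in $\mathbb A^{2n}$ of the hyperplanes
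\[
 y_i=0,\qquad y_i=u_i+b_i,\qquad u_{i+1}=y_i,\qquad u_{i+1}=u_i+b_i.
\]
Each equation prescribes the difference of two of the quantities $0,u_i,y_i$. The resulting graph is a necklace of triangles $u_i,y_i,u_{i+1}$, with every $y_i$ also joined to $0$. A subsystem is solvable if and only if the prescribed differences add up to zero along each of its simple cycles. Up to sign, a triangle gives $0$, a cycle around the necklace gives $b_1+\dots+b_n$, and a cycle containing the path $y_i,0,y_j$ gives $b_{i,j}$ or $b_{j,i}$. Therefore the same subsystems are solvable at every geometric point of $Z$.

Adjoin the hyperplane at infinity. It follows that each nonempty intersection of our hyperplanes is a projective subbundle of $\mathbb P^{2n}\times Z$. Blow up these intersections in order of increasing dimension, as in \cite{DP}. This exhibits the family of complements $\pi:\mathcal U\to Z$ as the complement of a relative normal crossings divisor in a smooth projective $Z$-scheme. The Kummer sheaf $\mathcal K$ on $\mathcal U$ defined by the summand has order prime to $p$, so it is tame. Under these conditions the sheaves $R^j\pi_!\mathcal K$ are lisse; see \cite{Il} or \cite[Section 4.7]{K1}.

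By \cite[3.3.1, 3.4.1]{De}, these sheaves are successive extensions of pure lisse sheaves of integral weights. In the Grothendieck group, write
\[
 \sum_j(-1)^jR^j\pi_!\mathcal K=\sum_\alpha m_\alpha\mathcal F_\alpha,
\]
with integers $m_\alpha\ne0$ and pairwise non-isomorphic irreducible pure lisse sheaves $\mathcal F_\alpha$ on $Z$. The trace function of this class is $\pm Q^n\cW$. We may suppose that the sum is not empty. Let $w$ be the largest weight that occurs.

If $\mathcal F_\alpha$ and $\mathcal F_\beta$ have weight $w$ and trace functions $t_\alpha$ and $t_\beta$, then for $Q=p^f$ the trace formula gives
\[
 Q^{-d-w}\sum_{Z(\F)}t_\alpha\overline{t_\beta}=\tr\big(\mathrm{Fr}^f\mid(\mathcal F_\alpha\otimes\mathcal F_\beta^\vee)_{\pi_1^{\mathrm{geom}}}\big)+o(1)\qquad(f\to\infty).
\]
The eigenvalues on the right have absolute value $1$. The tensor product is semisimple, so by Schur's lemma the eigenvalue $1$ has multiplicity $\delta_{\alpha=\beta}$. Hence the Ces\`aro mean over $f$ of $Q^{2n-d-w}\sum_{Z(\F)}|\cW|^2$ is $\sum m_\alpha^2>0$, the sum being over the $\mathcal F_\alpha$ of weight $w$. Comparison with \eqref{eq:meansquare} shows that $w\le2n$.

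Consequently $|\cW(\bb)|\le\sum_j\operatorname{rank}R^j\pi_!\mathcal K$. This sum of Betti numbers is $O_n(1)$, uniformly in $p$ and $\chi$, by \cite[Theorem 12]{K3}.
\end{proof}

\subsection{Shifts and dilations}
\begin{proof}[Proof of Proposition \ref{prop:bilinear}]
We return to a squarefree modulus $q$, and define $\bH=q^{-1}H$ and $\cW$ on $\Z/q\Z$ as above. They factor over the primes dividing $q$. In particular $\|\bH\|\ll q^\varepsilon$, and so
\begin{equation}\label{eq:trivial}
 \mathcal N(q,M)\ll q^\varepsilon(q+M).
\end{equation}
Put $B=\lceil q^{1/(k-1)}\rceil$ and $R=q/(10BM)$. In view of \eqref{eq:trivial} we may assume that $R\ge q^\varepsilon$, and we must show that $\mathcal N(q,M)\ll q^{1+\varepsilon}R^{-1/n}$, where $n=2k$.

Let $J$ be the operator of multiplication by $J(m)=B^{-1}\sum_{1\le b\le B}e(bm/q)$. We claim that
\begin{equation}\label{eq:Schatten}
 \|J\bH J\|_n^n\ll q^\varepsilon.
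\end{equation}
The left side is the trace of $(|J|^2\bH^*|J|^2\bH)^k$. The Fourier transform exchanges $\bH$ and $\bH^*$, by Lemma \ref{lem:FT}, and turns $|J|^2$ into an average of translations. So the trace is $\E\,\cW(\bb)$, where the $b_i$ are independent, and each is the difference of two independent uniform integers in $[1,B]$.

Call $p|q$ \emph{bad} for $\bb$ if fewer than four indices are free modulo $p$. By Lemma \ref{lem:words}, $|\cW(\bb)|$ is at most $O(q^\varepsilon)$ times the product of the bad primes. Hence it suffices to show, for each $d|q$, that all the primes dividing $d$ are bad with probability $O(q^\varepsilon/d)$.

If $p$ is bad, then at least $n-3$ indices are endpoints of arcs whose sums vanish modulo $p$. We can therefore choose $k-1$ such arcs in succession, each having an endpoint that has not yet been used. The corresponding linear forms are independent over $\F_p$. To see this, note that the substitution $(b_i,b_{i+1})\mapsto(b_i+1,b_{i+1}-1)$ alters exactly those arc sums that have $i$ as an endpoint.

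Fix a choice of arcs for each $p|d$; there are $O(q^\varepsilon)$ ways to do this. Putting the forms into echelon form gives, for each $p$, a set of $k-1$ indices $j$ such that $b_j$ is determined modulo $p$ by $b_1,\dots,b_{j-1}$. Let $d_j$ be the product of the primes for which $j$ lies in this set, so that $\prod_jd_j=d^{k-1}$. The probability that all the chosen forms vanish is at most
\[
 \prod_{j=1}^n\frac2{\min(d_j,B)}\le2^n\prod_{j=1}^nd_j^{-1/(k-1)}=\frac{2^n}d.
\]
This proves \eqref{eq:Schatten}.

Finally, we show that a large bilinear form would force $J\bH J$ to have many large singular values. Choose unit vectors $\alpha,\beta$, supported on $0<|m|\le M$, with $\sum\alpha_m\beta_{m'}H(m,m')=\mathcal N(q,M)$. Let $\mathcal P$ be the set of primes $r\le R$ not dividing $q$, so that $|\mathcal P|\gg R/\log q$. For $r\in\mathcal P$ and $|m|\le M$ we have $|rm|\le q/(10B)$, and hence $|J(rm)|\ge1/2$.

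Let $\mathbf A$ be the matrix, with rows indexed by $\Z/q\Z$ and columns by $\mathcal P$, whose $(rm,r)$ entry is $\alpha_m/J(rm)$ and whose other entries vanish. Define $\mathbf A'$ in the same way from $\beta$. Each column has norm at most $2$. Each row has $O(\log q)$ nonzero entries, because a nonzero integer of size less than $q$ has $O(\log q)$ prime factors. Thus $\|\mathbf A\|\|\mathbf A'\|\ll\log q$.

By the homogeneity in \eqref{eq:Hsym}, every diagonal entry of $\mathbf A^{\mathsf T}J\bH J\mathbf A'$ equals $\mathcal N(q,M)/q$. The norm $\|\cdot\|_n$ of a matrix is at least the $\ell^n$ norm of its diagonal. Therefore
\[
 |\mathcal P|^{1/n}\,\frac{\mathcal N(q,M)}q\le\|\mathbf A\|\,\|J\bH J\|_n\,\|\mathbf A'\|\ll q^\varepsilon,
\]
which is the required bound.
\end{proof}

\begin{thebibliography}{FKMS}
\bibitem[BM]{BM} R. W. Bruggeman and Y. Motohashi, \emph{A new approach to the spectral theory of the fourth moment of the Riemann zeta-function}, J. Reine Angew. Math. 579 (2005).
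\bibitem[Bu]{Bu} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. (3) 13 (1963).
\bibitem[CI]{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000).
\bibitem[DP]{DP} C. De Concini and C. Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. 1 (1995).
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[DFI1]{DFI1} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions. II}, Invent. Math. 115 (1994).
\bibitem[DFI2]{DFI2} W. Duke, J. Friedlander and H. Iwaniec, \emph{The subconvexity problem for Artin $L$-functions}, Invent. Math. 149 (2002).
\bibitem[FKMS]{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with trace functions}, arXiv:2511.09459.
\bibitem[GJ]{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.
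\bibitem[Guo]{Guo} J. Guo, \emph{On the positivity of the central critical values of automorphic $L$-functions for $GL(2)$}, Duke Math. J. 83 (1996).
\bibitem[Il]{Il} L. Illusie, Appendix to P. Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.
\bibitem[Ir]{Ir} A. J. Irving, \emph{Estimates for character sums and Dirichlet $L$-functions to smooth moduli}, Int. Math. Res. Not. (2016).
\bibitem[K1]{K1} N. M. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).
\bibitem[K2]{K2} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.
\bibitem[K3]{K3} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).
\bibitem[KMS]{KMS} E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. 186 (2017).
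\bibitem[Liu]{Liu} B. Liu, \emph{Improved zero-free half-planes for the quasi-Riemann hypothesis}, arXiv:2610.12234.
\bibitem[Mi]{Mi} D. Mili\'cevi\'c, \emph{Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli}, Compos. Math. 152 (2016).
\bibitem[OAI]{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\re s>7/8$}, preprint (2026), github.com/openai/math.
\bibitem[Pa]{Pa} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, arXiv:2511.08445.
\bibitem[PY]{PY} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of cube-free conductor}, Ann. of Math. 192 (2020).
\bibitem[SX]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).
\bibitem[Wu]{Wu} H. Wu, \emph{On Motohashi's formula}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem[Xu]{Xu} J. Xu, \emph{Stratification for multiplicative character sums}, Int. Math. Res. Not. (2020).
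\bibitem[XS]{XS} Y. Xu and H. Sang, \emph{Amplified moments and a refinement of the quasi-Riemann hypothesis}, arXiv:2610.15291.
\bibitem[Y1]{Y1} M. P. Young, \emph{Weyl-type hybrid subconvexity bounds for twisted $L$-functions and Heegner points on shrinking sets}, J. Eur. Math. Soc. 19 (2017).
\bibitem[Y2]{Y2} M. P. Young, \emph{Explicit calculations with Eisenstein series}, J. Number Theory 199 (2019).
\end{thebibliography}
\end{document}
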